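\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{Zh}{Theorem}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fill}{fill}

\begin{document}
\title{All Siegel disks of rational maps are Jordan domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that each boundary component of a Siegel disk or a Herman ring of a rational map is a Jordan curve. It passes through a critical point of the return map exactly when the rotation number satisfies Herman's condition. This settles the Douady--Sullivan conjecture for all rotation numbers.
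\end{abstract}

\maketitle

\section{Introduction}

A periodic Fatou component of a rational map on which the return map is conformally conjugate to an irrational rotation is a Siegel disk or a Herman ring. The Douady--Sullivan conjecture \cite{D1} predicts that Siegel disks are always bounded by Jordan curves. The conjecture is of a global nature, since it fails for relatively compact Siegel disks of general holomorphic maps \cite{Che}. In this paper we prove it with no condition on the map or on the rotation number. We first recall the earlier results.

For rotation numbers of bounded type, the quadratic case is due to Douady, Ghys, Herman and \'Swi\c{a}tek \cite{D2}, the cubic case to Zakeri \cite{Za}, and the case of all polynomials to Shishikura. The final result in this direction is the following.

\begin{Zh}[Zhang \cite{Z1}]
A fixed Siegel disk of a rational map, with rotation number of bounded type, is bounded by a quasi-circle containing a critical point.
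\end{Zh}

A boundary can be a quasi-circle through a critical point only for bounded type \cite{Pe}. For the other rotation numbers one therefore asks whether the boundary is a Jordan curve, and whether it contains a critical point. Both properties were proved for almost every rotation number by Petersen and Zakeri for quadratic polynomials \cite{PZ}, and by Zhang for all polynomials \cite{Z2}. For quadratic polynomials of high type, Shishikura and Yang \cite{SY} and Cheraghi \cite{Ch} proved that the boundary is a Jordan curve, which contains the critical point exactly for Herman numbers. The recent preprint \cite{BT} obtains the Jordan property for all quadratic Siegel disks from the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL}, and reports a related announcement by Lim. For polynomials of higher degree both questions appear in \cite[Conjecture III]{DLZ}.

An irrational $\theta$ is a \emph{Herman number} if every analytic circle diffeomorphism with rotation number $\theta$ is analytically linearizable. All Diophantine numbers are Herman numbers.

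\begin{Main}
Let $f$ be a rational map of degree at least two, and let $D$ be a Siegel disk or a Herman ring of $f$, with period $s$ and rotation number $\theta$. Then every component of $\partial D$ is a Jordan curve. This curve contains a critical point of $f^s$ if and only if $\theta$ is a Herman number.
\end{Main}

The Jordan property comes from the following estimate, where $\Delta$ is the unit disk. It was obtained in \cite[Theorem 1.2]{BT} for quadratic polynomials whose critical point is not on $\partial D$.

\begin{ThA}
Let $D$ be a Siegel disk of a rational map of degree at least two, with $\overline D\subset\C$, and let $h:\Delta\to D$ be a linearizing isomorphism. Then
$$\int_0^1\max_{|u|=r}|h'(u)|\,dr<\infty .$$
\end{ThA}

Our constants depend on $f$, so we do not recover the quasi-circle bound of \cite{Z1}. The proof shows in passing that $\theta$ is a Brjuno number. That fact is already known: see \cite{DLZ} for polynomials, and Geyer \cite{Ge} and Okuyama \cite{Ok} for rational maps.

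The proof has two ingredients. The first is a sequence of almost invariant disks $W_k$ which approximate $D$. They play the role of Yoccoz's renormalizations \cite{Y1}, of P\'erez-Marco's quasi-invariant curves \cite{PM}, and of the pseudo-Siegel disks of \cite{DL}. We construct them directly from the quadratic differential $(f^p)'(z)\,dz^2/(f^p(z)-z)^2$, where $p$ is a closest return time.

The second is the hyperbolic area argument by which Ye \cite{Ye} reproved Sullivan's no wandering domain theorem. (Hyperbolic area and quadratic differentials are also among the tools of \cite{Ge}.) We apply it twice to rescaled limits of high iterates. It shows that the next closest return is not close to the identity near $\partial W_k$, and that the natural scale of $W_k$ tends to zero faster than any power of $1/k$ (Theorem B).

In \S2 we construct the disks $W_k$ and state Theorem B. In \S3 we compare $W_{k+1}$ with $W_k$, and derive Theorem A and the Main Theorem from Theorem B. In \S4 we prove Theorem B.

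\section{Almost invariant disks}

\subsection{Notation}
Except in \S3.4, $f$ is a rational map of degree $d\ge2$ with Julia set $J$, and $D$ is a fixed Siegel disk centered at $0$ with rotation number $\theta\in(0,1)$. The point $0$ has a preimage outside $D$, which we place at $\infty$. After a dilation, the linearizing map $h:\Delta\to D$ satisfies $h'(0)=1$. We write $B(z,r)$ for Euclidean disks and $\Delta_r=B(0,r)$.

Put $\alpha_0=\theta$, $\alpha_{k+1}=\{1/\alpha_k\}$, $\lambda_k=(\alpha_0\cdots\alpha_{k-1})^{-1}$ and $\varepsilon_k=(-1)^{k-1}$. Let $q_k$ be the denominators of the convergents of $\theta$. We have
$$q_{k-1}\theta\equiv\varepsilon_k/\lambda_k \pmod 1,\quad q_k<\lambda_k<2q_k,\quad q_{k+2}\ge2q_k,\quad \alpha_k\alpha_{k+1}<1/2 .$$
Moreover,
\begin{equation}\label{gaps}
\text{the points } j\theta\lambda_k,\ 0\le j<q_k, \text{ cut } \mathbb R/\lambda_k\mathbb Z \text{ into arcs with lengths in } [1,2].
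\end{equation}

The level $k$ is always assumed to be large. The letters $C$ and $c$ denote positive constants which do not depend on the level. When only one level is involved we write $p=q_{k-1}$ and $q=q_k$, and drop the index $k$ elsewhere.

For a meromorphic function $g$ let
$$K_g(z,z')=\frac{g'(z)g'(z')(z-z')^2}{(g(z)-g(z'))^2}.$$
If $g$ is univalent in a disk in which $z$ and $z'$ are at hyperbolic distance $\varrho\le1$, then Goluzin's inequality \cite{Po} gives
\begin{equation}\label{gol}
K_g(z,z')=1+O(\varrho^2).
\end{equation}
We say that $f$ is \emph{regular up to time $N$} on a set if $f^0,\dots,f^N$ are finite and injective on that set.

\subsection{The construction}
Consider the quadratic differential
$$Q=\frac{(f^p)'(z)}{(f^p(z)-z)^2}\,dz^2 .$$
By the chain rule, if $f^p\circ\psi=\psi\circ G$, then
\begin{equation}\label{pull}
\psi^*Q=K_\psi(u,G(u))\,\frac{G'(u)}{(G(u)-u)^2}\,du^2 .
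\end{equation}
At $0$ the differential $Q$ has a double pole with leading coefficient $\gamma=-1/(4\sin^2(\pi/\lambda))$. Hence there is a unique germ $\varphi_k(u)=u+O(u^2)$ such that
\begin{equation}\label{ode}
\varphi_k^*Q=\gamma\,du^2/u^2 .
\end{equation}

\begin{definition}
Let $r_k$ be the largest radius such that $\varphi_k$ extends meromorphically to $\Delta_{r_k}$ with $f^{q}\circ\varphi_k$ injective. It is finite because $d\ge2$. Put $W_k=\varphi_k(\Delta_{r_k})$ and, for $\Im\zeta>0$ and $t\ge 0$,
$$\Psi_k(\zeta)=\varphi_k(r_ke^{2\pi i\zeta/\lambda_k}),\qquad W_k(t)=\{0\}\cup\Psi_k(\{\Im\zeta>t\}).$$
We call $\ell=\Im\zeta$ the \emph{height} of $\zeta$.
\end{definition}

\begin{lemma}\label{conv}
We have $\liminf r_k\ge1$, and $\varphi_k\to h$ locally uniformly in $\Delta$. The domains $W_k$ lie in a fixed disk $\Delta_{R_0}$.
\end{lemma}
\begin{proof}
Let $\xi=e^{2\pi ip\theta}$. By (\ref{pull}), $h^*Q=K_h(u,\xi u)\,\gamma\,du^2/u^2$. So near $0$,
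$$\varphi_k^{-1}\circ h(u)=u\exp\int_0^u\Big(\sqrt{K_h(t,\xi t)}-1\Big)\frac{dt}t .$$
Since $\xi\to1$, the right side tends to the identity locally uniformly in $\Delta$. This gives the first assertion. In particular $W_k$ contains the invariant disk $h(\Delta_{1/2})$. As $f$ is injective on $W_k$ and $f(\infty)=0$, the domain $W_k$ misses a fixed neighborhood of $\infty$.
\end{proof}

We will use three consequences of Koebe's theorems for $\varphi_k$.
\begin{itemize}
\item[(K1)] If $\ell=\Im\zeta$ is large, then $\Psi$ is univalent and nearly affine on $B(\zeta,10)$.
\item[(K2)] If $0\le t<\ell$, then $W_k(t)\supset B(\Psi(\zeta),(\ell-t)|\Psi'(\zeta)|/4)$.
\item[(K3)] If $\zeta$ and $\zeta'$ lie on a vertical line and have heights in $[1,L]$, where $2\le L\le\lambda$, then $|\Psi'(\zeta')|+|\Psi(\zeta')-\Psi(\zeta)|\le L^C|\Psi'(\zeta)|$.
\end{itemize}

\begin{lemma}\label{rot}
There is an absolute constant $A$ with the following property. For $0\le j\le2q$ there is a holomorphic map $g_j$ on $\{\Im\zeta\ge A\}$, commuting with $\zeta\mapsto\zeta+\lambda$, such that $f^j\circ\Psi=\Psi\circ g_j$ and
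$$g_j(\zeta)=\zeta+j\theta\lambda+O(\ell^{-1}),\quad g_j'(\zeta)=1+O(\ell^{-2}),\quad g_p(\zeta)=\zeta+p\theta\lambda+O(\ell^{-2}).$$
All the error terms are less than $1/100$, and \emph{(K1)} holds for $\ell\ge A$.
\end{lemma}
\begin{proof}
Near $0$ put $G=\varphi^{-1}\circ f^p\circ\varphi$. In the coordinate $\zeta$ it has the form $\zeta\mapsto\zeta+\varepsilon+\tau(\zeta)$, where $\tau$ is $\lambda$-periodic and $\tau(i\infty)=0$. Equations (\ref{pull}) and (\ref{ode}) give
$$K_\varphi(u,G(u))\,(1+\tau')=\frac{\sin^2(\pi(\varepsilon+\tau)/\lambda)}{\sin^2(\pi/\lambda)} .$$
Suppose that $\tau$ is defined, with $|\tau|\le\tau_0$, on and above the line of height $\ell\ge A$. Here $\tau_0$ is a small absolute constant. By (\ref{gol}), on this line
$$\tau'=c_\lambda\tau+O(|\tau|^2+\ell^{-2}),\qquad c_\lambda=2\varepsilon(\pi/\lambda)\cot(\pi/\lambda).$$
The number $c_\lambda$ is real and $|c_\lambda|\ge1$. At a point where $|\tau|$ is maximal on the line, $\operatorname{Re}(\bar\tau\tau')=0$. Hence $|\tau|\le C\ell^{-2}$ on the line. If $A$ is large this is less than $\tau_0/2$, and $\tau$ continues a little below the line with $|\tau|\le\tau_0$. By continuity $\tau$ is defined, and is $O(\ell^{-2})$, for all $\ell\ge A$.

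Let $j\le q$. The map $\psi=f^j\circ\varphi$ is univalent and $f^p\circ\psi=\psi\circ G$. Near $i\infty$ the lift $g_j$ exists, with $g_j(\zeta)-\zeta\to j\theta\lambda$. By (\ref{pull}),
$$(g_j')^2=K_\psi(u,G(u))/K_\varphi(u,G(u)).$$
The right side is holomorphic and equal to $1+O(\ell^{-2})$ for $\ell\ge A$. Integrating its square root from $i\infty$, we extend $g_j$ with the stated bounds. Its values lie in the upper half-plane, so the identity $f^j\circ\Psi=\Psi\circ g_j$ persists. For $q<j\le2q$ we put $g_j=g_{j-q}\circ g_q$ and increase $A$.
\end{proof}

Thus $f$ is regular up to time $2q_k$ on $W_k(A)$. A \emph{cell of level $k$} is a set $\Psi_k(B(\zeta,1/4))$ with $\Im\zeta\ge A+1$, and $\Psi_k(\zeta)$ is its center. By (\ref{gaps}), the images of a cell under $f^j$, $0\le j<q_k$, are pairwise disjoint. Since $f^j\circ\Psi_k$ is univalent on $B(\zeta,1)$, these images are convex, with inradius comparable to their diameter.

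\subsection{Consequences of maximality}
The maximality of $r_k$ can be seen at every point near the boundary.

\begin{lemma}\label{max}
There is a constant $M$ such that if $A\le\ell=\Im\zeta\le\lambda$, then $f$ is not regular up to time $2q$ on $B(\Psi(\zeta),\ell^M|\Psi'(\zeta)|)$.
\end{lemma}
\begin{proof}
By (K3) it suffices to treat $\ell=A$. Suppose that $f$ is regular up to time $2q$ on $B(\Psi(\zeta),M_0|\Psi'(\zeta)|)$, where $M_0$ is very large. Every $\zeta_1$ of height $A$ is within distance $2$, modulo $\lambda$, of some $g_j(\zeta)$ with $j<q$. By Koebe's theorem, $f$ is then regular up to time $q$ on $B(\Psi(\zeta_1),cM_0|\Psi'(\zeta_1)|)$.

Use the coordinate $v=(z-\Psi(\zeta_1))/\Psi'(\zeta_1)$. The map $f^p$ is univalent for $|v|<cM_0$. Its value at $v=0$ is bounded, and its derivative there is close to $1$. So on bounded sets it is close to an affine map. By (\ref{ode}),
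$$\Psi'=\pm\frac{\pi/\lambda}{\sin(\pi/\lambda)}\cdot\frac{f^p(\Psi)-\Psi}{\sqrt{(f^p)'(\Psi)}} .$$
This is a small perturbation of a linear differential equation with bounded coefficients. So for $M_0$ large, $\Psi$ extends to $B(\zeta_1,5A)$, with $\Psi'\ne0$, and with $v(\Psi)$ and $v(f^p\circ\Psi)$ bounded independently of $M_0$. These extensions fit together on $\{\Im\zeta>-3A\}$. Thus $\varphi$ extends to a larger disk $\Delta_R$, where it satisfies (\ref{ode}) and has no critical point.

The extension is injective. By (\ref{ode}) it vanishes only at $0$. If $\varphi(u_1)=\varphi(u_2)\neq0$, the local transition from $u_1$ to $u_2$ preserves $du^2/u^2$. So it is $u\mapsto u_2u/u_1$ or $u\mapsto u_1u_2/u$. In the first case the identity $\varphi(u_2u/u_1)=\varphi(u)$ continues to $0$ and gives $u_1=u_2$. In the second case $\varphi(u_1u_2/u)=\varphi(u)$ for $|u_1u_2|/R<|u|<R$. Then $\varphi'(\sqrt{u_1u_2})=0$, which is impossible.

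Finally, (\ref{pull}) gives $(g_q')^2=K_{f^q}(\Psi,f^p\circ\Psi)$. By (\ref{gol}) the right side is $1+O(M_0^{-2})$ for $-3A<\Im\zeta\le A$. So $g_q$ extends to $\{\Im\zeta>-3A\}$ with $|g_q'-1|<1/10$. It maps $\{\Im\zeta>-A\}$ injectively into $\{\Im\zeta>-3A\}$. Hence $f^q\circ\varphi$ is injective on a disk larger than $\Delta_{r_k}$, a contradiction.
\end{proof}

Put
$$F_k(\ell)=\max_{\Im\zeta=\ell}|\Psi_k'(\zeta)|,\qquad\delta_k=F_k(A).$$
The function $F_k$ is decreasing by the maximum principle, and $F_k(\ell)\le4R_0/\ell$ by (K2).

\begin{lemma}\label{julia}
We have $\delta_k\to0$. If $A\le\Im\zeta_k\le C$, then all limit points of $\Psi_k(\zeta_k)$ lie in $J$.
\end{lemma}
\begin{proof}
If $\delta_k\not\to0$, a fixed disk $V$ lies in cells of arbitrarily high levels. Its forward images are bounded and pairwise disjoint, and $\diam f^p(V)\ge c$ along these levels. So $V$ lies in the Fatou set, and the iterates have a non-constant limit on it. By Sullivan's theorem and the classification of periodic components, $V$ is eventually mapped into a rotation domain. There its images cannot be pairwise disjoint.

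Suppose that $z_k=\Psi_k(\zeta_k)\to z\notin J$ along a subsequence. We have $f^p(z_k)\to z$ and $|(f^p)'(z_k)|\asymp1$. So $z$ lies in a rotation domain, and $f$ is regular for all time on a disk about $z$. This contradicts Lemma~\ref{max}.
\end{proof}

\subsection{The area argument}
For a finite set $S$ with at least three points, let $\rho_S$ be the hyperbolic density of $\widehat\C\setminus S$. Its total area is $2\pi(\#S-2)$. By the Schwarz lemma,
\begin{equation}\label{schwarz}
\rho_Z\le(f^j)^*\rho_S\quad\text{if $S$ contains $f^j(Z)$ and the critical values of $f^j$.}
\end{equation}
Fix a finite forward invariant set $S_0\supset\{0,\infty\}$ with at least three points. Let $S_N$ be the union of $S_0$ and the critical values of $f^N$. These sets increase, $f(S_N)\subset S_{N+1}$, and $\#S_N\le CN$. The next lemma is the form of Ye's argument \cite{Ye} that we need.

\begin{lemma}\label{area}
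There is a constant $C_0$ with the following property. For each $n$, let $v_n$ be an affine coordinate, $Z_n$ a finite set, and $\mathcal J_n\subset\{0,\dots,2N_n\}$ a set of $N_n\ge 1$ times, with $f^j(Z_n)\subset S_{2N_n}$ for $j\in\mathcal J_n$. Let $U\subsetneq\C$ be a simply connected domain, each of whose boundary points is a limit of points of $v_n(Z_n)$. Let $E\subset U$ be compact. Suppose that for every $n$ the maps $f^j\circ v_n^{-1}$, $j\in\mathcal J_n$, are at most $d'$-to-one on $E$ and have pairwise disjoint images. Then the hyperbolic area of $E$ in $U$ is at most $C_0d'$.
\end{lemma}
\begin{proof}
One of the $N_n$ images has $\rho_{S_{2N_n}}$-area at most $C_0$. By (\ref{schwarz}), the $\rho_{v_n(Z_n)}$-area of $E$ is at most $C_0d'$. For every finite $Z\subset\partial U$ with at least three points we have $\liminf\rho_{v_n(Z_n)}\ge\rho_Z$ on $U$. As $Z$ becomes dense in $\partial U$, $\rho_Z$ tends to the hyperbolic density of $U$. Fatou's lemma completes the proof.
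\end{proof}

Subtracting a multiple of $\lambda$ from $g_q(\zeta)-\zeta$, we get a $\lambda$-periodic function $X=X_k$ with
$$f^q(\Psi(\zeta))=\Psi(\zeta+X(\zeta)),\qquad X(\zeta)=-\varepsilon\alpha+O(\ell^{-1}),\qquad|X|<2 .$$
Although $\alpha$ may be arbitrarily small, $X$ is never small near the boundary.

\begin{lemma}\label{front}
There is $\eta>0$ such that every continuum of diameter at least $1$ in the strip $A+1\le\Im\zeta\le A+30$ contains a point where $|X|\ge\eta$.
\end{lemma}
\begin{proof}
Suppose not. By Montel's theorem and the identity theorem there are a sequence of levels and real numbers $t_k$ such that $X(t_k+\cdot)\to0$ locally uniformly on $\{\Im\zeta>A\}$. To lighten the notation we translate $\zeta$ so that $t_k=0$. We work in the coordinates $v_k=(z-\Psi(iA))/\Psi'(iA)$. Pass to a subsequence with the following properties:
\begin{itemize}
\item $\Psi$ converges to a univalent map $\Psi_\infty$ of the upper half-plane;
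\item $g_p$ converges, modulo $\lambda$, to a map $g(\zeta)=\zeta+\varepsilon+O(\ell^{-2})$;
\item the sets $S_q$ converge in the Hausdorff topology of the sphere;
\item on each closed disk with rational center and radius, $f^q$ tends to the identity either along the whole sequence or along no subsequence.
\end{itemize}
Consider the open set of points near which $f^q$ tends uniformly to the identity. It does not change under further extraction. Let $U$ be its component containing $\Psi_\infty(\{\Im\zeta>A\})$.

\emph{Step 1: the domain $U$.} On a compact subset of $U$, the map $f^{3q}$ is eventually injective and close to the identity. An orbit which meets $\infty$ ends at the center of $D$, whose $v_k$-coordinate tends to infinity by Lemma~\ref{julia}. So $f$ is eventually regular up to time $2q$ on each compact subset of $U$. By Lemma~\ref{max}, $U\ne\C$.

Let $\Gamma\subset U$ be a Jordan curve. By Koebe's theorem, in the original coordinate the curves $f^j(\Gamma)$, $j\le q$, are bounded and have diameter $O(\delta_k)$. Since $f$ is bounded on them for $j<q$, they surround no pole of $f$. So $f^q$ is holomorphic inside $\Gamma$, and tends to the identity there. Thus $U$ is simply connected.

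Every point of $\partial U$ lies in the limit of $S_q$. Otherwise, the inverse branch of $f^q$ which is near the identity extends univalently to a disk about that point. These branches form a normal family, so they tend to the identity on the disk. Then the disk lies in $U$, which is absurd.

\emph{Step 2: limits of returns.} Let $0<l=l(k)<q$. Suppose that $f^l$ maps some point of a fixed compact subset of $U$ into a fixed compact subset of $U$. The composition of the univalent maps $f^l$ and $f^{q-l}$ tends to the identity. So along a subsequence either both converge on $U$ to univalent maps, or one converges to a constant belonging to $U$. In the first case both limits map $U$ into $U$, because the iterates commute with $f^q$. They are then mutually inverse automorphisms of $U$.

For $l=p$ the first case occurs, and the limit $T$ satisfies $T\circ\Psi_\infty=\Psi_\infty\circ g$. As $\ell\to\infty$, the hyperbolic displacement of $T$ at $\Psi_\infty(i\ell)$ tends to $0$, and $T'(\Psi_\infty(i\ell))\to1$. Hence $T$ is not hyperbolic. If it were elliptic, these points would tend to its fixed point and $T$ would be the identity, which it is not. So $T$ is parabolic. It follows that the second case never occurs, since the constant would be fixed by $T$.

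Choose a conformal map $\Phi$ of $U$ onto the upper half-plane which conjugates $T$ to $w\mapsto w\pm1$. Any limit $T_1$ of maps $f^l$ as above commutes with $T$, so it is conjugated to a real translation $w\mapsto w+t$. We claim that $|t|>1/2$. The univalent map $\Theta=\Phi\circ\Psi_\infty$ satisfies $\Theta\circ g=\Theta\pm1$. By Koebe's theorem, $\Theta'(i\ell+\cdot)\to\pm1$ on bounded sets as $\ell\to\infty$. If $|t|\le1/2$, then $T_1(\Psi_\infty(i\ell))\in\Psi_\infty(B(i\ell,3/4))$ for large $\ell$. Then $g_l(i\ell)\in B(i\ell,3/4)+\lambda\mathbb Z$ for large $k$. This contradicts (\ref{gaps}) and Lemma~\ref{rot}.

\emph{Step 3: the contradiction.} Let $E=\Phi^{-1}([0,1/4]\times[\epsilon,1])$. Suppose that $f^j(z)=f^{j'}(z')$, with $z,z'\in E$ and $0\le j<j'<q$, for infinitely many $k$. Then $f^q(z)=f^{j'-j}(f^q(z'))$. So a limit of $f^{j'-j}$ maps a point of $E$ into $E$, contrary to Step 2. Thus the sets $f^j(E)$, $0\le j<q$, are eventually disjoint. Lemma~\ref{area}, applied to the sets $S_q$, bounds the area of $E$ by $C_0$. This is false for small $\epsilon$.
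\end{proof}

Let $\mu(\ell)=\max_{\Im\zeta=\ell}|X(\zeta)|$. The next lemma says that at most heights $X$ behaves like a single Fourier mode of bounded frequency.

\begin{lemma}\label{mode}
There are a constant $\kappa\ge1$ and functions $\omega=\omega_k\ge0$, with $\int_{A+11}^\infty\omega\le C$, such that for $\ell\ge A+11$:
\begin{itemize}
\item[1.] $\mu(\ell)\ge ce^{-\kappa\ell}$ and $\mu(\ell+1)\ge e^{-\kappa}\mu(\ell)$;
\item[2.] $|X(\zeta)|\ge(1-\omega(\ell)-C/\ell)\,\mu(\ell)$ whenever $\Im\zeta=\ell$;
\item[3.] $\mu(\ell)\le C\max(\alpha,e^{-\pi\ell})$.
\end{itemize}
\end{lemma}
\begin{proof}
By the three circles theorem $\log\mu$ is convex, and it decreases to $\log\alpha$. Let $-\nu(\ell)$ be its right derivative. Since $\mu(A)<2$ and $\mu(A+1)\ge\eta$, we have $0\le\nu\le\kappa$ on $[A+1,\infty)$. This gives the first assertion.

Put $V(\ell)=\nu(\ell-10)-\nu(\ell+10)$. Then $0\le V\le\kappa$ and $\int V\le20\kappa$. Choose $\zeta_*$ of height $\ell$ with $|X(\zeta_*)|=\mu(\ell)$. By convexity, the function $X(\zeta)e^{-i\nu(\ell)(\zeta-\zeta_*)}/X(\zeta_*)$ has modulus at most $e^{10V(\ell)}$ on $B(\zeta_*,10)$. It equals $1$ at $\zeta_*$. The Schwarz--Pick lemma gives
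\begin{equation}\label{wv}
X(\zeta)=X(\zeta_*)\,e^{i\nu(\ell)(\zeta-\zeta_*)}\,(1+O(V(\ell)))\quad\text{on }B(\zeta_*,5).
\end{equation}
Since $g_j$ commutes with $g_q$, for $j<q$ we also have
\begin{equation}\label{comm}
X(g_j(\zeta))=g_j(\zeta+X(\zeta))-g_j(\zeta)=X(\zeta)(1+O(\ell^{-2})).
\end{equation}
Given $\zeta$ of height $\ell$, choose $j<q$ with $g_j(\zeta)\in B(\zeta_*,2)+\lambda\mathbb Z$. The height of $g_j(\zeta)$ is $\ell+O(1/\ell)$. So (\ref{wv}) and (\ref{comm}) give the second assertion, with $\omega=CV$.

Taking $j=p$ and $\zeta=\zeta_*$, we get $|e^{i\nu(\ell)}-1|\le C(V(\ell)+\ell^{-2})$. So once $\nu\le\pi$ we have $\nu\le C(V+\ell^{-2})$. The integral of this bound is at most $C$, and hence $\mu\le C\alpha$ from that height on. Below that height $\mu(\ell)\le Ce^{-\pi\ell}$.
\end{proof}

The remaining input is a rate in Lemma~\ref{julia}. We prove it in \S4.

\begin{ThB}
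For every $b>0$ we have $\delta_n<n^{-b}$ for all large $n$.
\end{ThB}

\section{Proof of the Main Theorem assuming Theorem B}

\subsection{Two consecutive levels}
Theorem B is not used in this subsection. The map $f^{q_k}$ moves points by $X_k$ in the coordinate of level $k$, and by about $1$ in the coordinate of level $k+1$. So if $z=\Psi_k(\zeta)=\Psi_{k+1}(w)$ and both heights are at least $A$, then by (K1)
\begin{equation}\label{ratio}
|\Psi_{k+1}'(w)|\asymp|f^{q_k}(z)-z|\asymp|X_k(\zeta)|\,|\Psi_k'(\zeta)| .
\end{equation}

\begin{lemma}\label{nest}
There is a constant $A_1\ge A+20$ such that $W_{k+1}(A_1)\subset W_k(A+20)$.
\end{lemma}
\begin{proof}
The domain $W_{k+1}(A_1)$ is connected and contains $0$. If the inclusion fails, it contains the $\Psi_k$-image of an arc of diameter at least $1$ in the strip $A+20\le\Im\zeta\le A+21$. By Lemma~\ref{front} it contains a point $z=\Psi_k(\zeta)$, with $\zeta$ in this strip and $|X_k(\zeta)|\ge\eta$. By (K2) and (\ref{ratio}),
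$$W_{k+1}(A)\supset B\big(z,c\eta(A_1-A)|\Psi_k'(\zeta)|\big).$$
On this set $f$ is regular up to time $2q_k$. For large $A_1$ this contradicts Lemma~\ref{max}.
\end{proof}

So $\Psi_{k+1}=\Psi_k\circ\chi$ on $\{\Im w>A_1\}$, where $\chi=\chi_k$ is univalent and $\chi(w+\lambda_{k+1})=\chi(w)+\lambda_k$. Put $A_2=A_1+2$.

\begin{lemma}\label{depth}
If $|\Im w-A_2|\le1$ and $\ell=\Im\chi(w)$, then
$$|\Psi_{k+1}'(w)|\le Ce^{-\ell}|\Psi_k'(\chi(w))| .$$
\end{lemma}
\begin{proof}
If $\ell$ is bounded, or if $\alpha_k\le e^{-\pi\ell/2}$, this follows from (\ref{ratio}) and Lemma~\ref{mode}(3). Otherwise $|X_k|\le C\alpha_k$ at all heights above $\ell/2$. So the first $4/\alpha_k$ iterates of $f^{q_k}$ map $W_k(\ell/2+C)$ into $W_k(\ell/2)$. Since $2q_{k+1}/q_k\le4/\alpha_k$, the map $f$ is regular up to time $2q_{k+1}$ on $W_k(\ell/2+C)$. By (K2) and (\ref{ratio}), for large $\ell$ this set contains $B(\Psi_{k+1}(w),c\ell|\Psi_{k+1}'(w)|)$. Lemma~\ref{max} at level $k+1$ now shows that $\ell$ is bounded.
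\end{proof}

For $L>A_1$ put
$$Y(L)=Y_k(L)=\min_{\Im w=L}\Im\chi(w)\ \ge A+20,\qquad\beta_k=\frac{\lambda_k}{2\pi}\log r_k .$$
The function $\Im\chi(w)-\alpha_k\Im w$ is a harmonic function of $e^{2\pi iw/\lambda_{k+1}}$ in a disk, with value $\beta_k-\alpha_k\beta_{k+1}$ at the center. So $Y$ is concave, and
\begin{equation}\label{Y}
Y'\ge\alpha_k,\qquad\lim_{L\to\infty}(Y(L)-\alpha_kL)=\beta_k-\alpha_k\beta_{k+1},\qquad W_{k+1}(L)\subset W_k(Y(L)).
\end{equation}

\begin{lemma}\label{speed}
There is a constant $A_3>A_1$ such that for almost every $L\ge A_3$ we have $Y'(L)\ge c\mu(Y(L))$ and
$$\max_{\Im w=L}|\chi'(w)|\le\Big(1+\frac CL\Big)\Big(1+C\omega(Y(L))+\frac C{Y(L)}\Big)Y'(L).$$
\end{lemma}
\begin{proof}
Writing $f^{q_k}$ in the two coordinates gives
$$\chi(w+\varepsilon_{k+1}+O(L^{-2}))=\chi(w)+X(\chi(w)),\qquad L=\Im w.$$
By Koebe's theorem, $|\chi'(w)|=|X(\chi(w))|(1+O(1/L))$. Choose $A_3$ so that this error is less than $1/2$ for $L\ge A_3$. In particular $|\chi'(w)|\le(1+C/L)\mu(Y(L))$.

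Let $Y$ be differentiable at $L$, and let $w$ realize the minimum. Then $\chi'(w)$ is real and equals $Y'(L)$. Put $\tilde\omega(\ell)=\omega(\ell)+C/\ell$. Lemma~\ref{mode}(2) gives
\begin{equation}\label{low}
(1+C/L)\,Y'(L)\ge(1-\tilde\omega(Y(L)))\,\mu(Y(L)).
\end{equation}
The set where $\tilde\omega>1/2$ has bounded measure. So there is a point of differentiability $L'\ge L$ with $Y(L')\le Y(L)+C$ and $\tilde\omega(Y(L'))\le1/2$. By concavity and Lemma~\ref{mode}(1),
$$Y'(L)\ge Y'(L')\ge c\mu(Y(L')) \ge c'\mu(Y(L)).$$
This is the first assertion. The second follows from (\ref{low}) where $\tilde\omega(Y(L))\le1/2$, and from the first assertion elsewhere.
\end{proof}

\subsection{Proof of Theorem A and of the Jordan property}
The statement of Theorem A is unchanged by passing to an iterate, and by a M\"obius change of coordinate which keeps $D$ bounded. So we may use the normalization of \S2.1. Put
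$$I_k=\int_A^\infty F_k(\ell)\,d\ell=\int_0^{r_ke^{-2\pi A/\lambda_k}}\max_{|u|=r}|\varphi_k'(u)|\,dr .$$
Since $F_k$ is decreasing, $F_{k+1}(L)\le F_k(Y(L))\max_{\Im w=L}|\chi'(w)|$. By Lemma~\ref{speed} and the substitution $\ell=Y(L)$,
$$\int_{A_3}^\infty F_{k+1}(L)\Big(1-\frac CL\Big)dL\le\int_{A+20}^\infty F_k(\ell)\Big(1+C\omega(\ell)+\frac C\ell\Big)d\ell .$$
We have $\int\omega\le C$ and $F_k(\ell)\le\min(\delta_k,4R_0/\ell)\le C(\delta_k/\ell)^{1/2}$. Hence
$$I_{k+1}\le I_k+C\big(\delta_k^{1/2}+\delta_{k+1}^{1/2}\big).$$
By Theorem B the sequence $I_k$ is bounded. Theorem A follows from Lemma~\ref{conv} and Fatou's lemma.

By Theorem A, $h(ru)$ converges uniformly on the unit circle as $r\to1$. So $h$ extends continuously to $\overline\Delta$. Suppose that $h(u_1)=h(u_2)$ with $|u_1|=|u_2|=1$. Applying the iterates of $f$, we get $h(u_1u)=h(u_2u)$ on a dense subset of the circle, and therefore on $\overline\Delta$. So $u_1=u_2$. Thus $\partial D$ is a Jordan curve.

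\subsection{Critical points}
Ghys \cite{Gh} proved that if $\theta$ is a Herman number and $\partial D$ is a Jordan curve, then $\partial D$ contains a critical point. We prove the converse by following heights through the levels, as was done for quadratic maps of high type in \cite{Ch,SY}. Put
$$\mathcal B_n=\sum_{k\ge n}\frac{\lambda_n}{\lambda_k}\log\frac1{\alpha_k},\qquad
\mathcal E_\alpha(y)=\begin{cases}e^y,&y\le\log(1/\alpha),\\ (y-\log(1/\alpha)+1)/\alpha,&y\ge\log(1/\alpha).\end{cases}$$
Yoccoz \cite{Y2} showed that $\theta$ is a Herman number if and only if $\mathcal B_0<\infty$ and for every $m$ there is $n\ge m$ with $\mathcal E_{\alpha_{n-1}}\circ\dots\circ\mathcal E_{\alpha_m}(0)\ge\mathcal B_n$.

\begin{lemma}\label{height}
There are constants $C_1$ and $C_2$ such that, for all large $k$ and $n$ and all $L\ge A_3+1$,
$$\kappa Y_k(L)\ge\mathcal E_{\alpha_k}^{-1}(\kappa L)-C_1,\qquad\kappa\beta_n\ge\mathcal B_n-C_2 .$$
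\end{lemma}
\begin{proof}
By Lemmas~\ref{speed} and \ref{mode}(1), $Y'\ge ce^{-\kappa Y}$. So $\kappa Y(L)\ge\log(\kappa L)-C$. This is the first inequality when $\kappa L\le1/\alpha_k$. For larger $L$, apply it at $\max(A_3+1,1/(\kappa\alpha_k))$ and use $Y'\ge\alpha_k$.

Letting $L\to\infty$ and using (\ref{Y}), we get $\kappa(\beta_k-\alpha_k\beta_{k+1})\ge\log(1/\alpha_k)-C$. Multiply by $\lambda_n/\lambda_k$ and sum over $k\ge n$. Since $\liminf\beta_k/\lambda_k\ge0$ by Lemma~\ref{conv}, the second inequality follows.
\end{proof}

In particular $\mathcal B_0<\infty$. Suppose that $\theta$ is not a Herman number. Then there is $m$ such that the sequence $y_m=0$, $y_{n+1}=\mathcal E_{\alpha_n}(y_n)$ satisfies $y_n<\mathcal B_n$ for all $n\ge m$. As $y_{n+1}\ge y_n+1$, we can fix a large $k_0$ with
$$y_{k_0}\ge4C_1+C_2+\kappa(A_3+1).$$
Let $E\subset D$ be compact. For large $n$, Lemmas~\ref{conv} and \ref{height} give
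$$E\subset\varphi_n(\Delta)=W_n(\beta_n)\subset W_n((y_n-C_2)/\kappa).$$
Put $e_n=C_2$, and $e_k=C_1+\max(\alpha_k,1/2)\,e_{k+1}$ for $k<n$. Since $\alpha_k\alpha_{k+1}<1/2$, we have $e_k\le4C_1+C_2$. On $[2,\infty)$ the function $\mathcal E_{\alpha_k}^{-1}$ has Lipschitz constant $\max(\alpha_k,1/2)$. So (\ref{Y}) and Lemma~\ref{height} give, by downward induction,
$$E\subset W_k((y_k-e_k)/\kappa),\qquad k_0\le k\le n .$$
Hence $D\subset W_{k_0}(A_3)$, and $\overline D\subset W_{k_0}$. As $f$ is injective on $W_{k_0}$, there is no critical point on $\partial D$. This proves the Main Theorem for fixed Siegel disks.

\subsection{Periodic domains and Herman rings}
Replacing $f$ by $f^s$, we may assume that $D$ is fixed. If $D$ is a Herman ring, we use Shishikura's surgery \cite{Sh}. Let $\Sigma$ be a component of $\partial D$, let $\Gamma\subset D$ be an invariant analytic curve, and let $V$ be the component of $\widehat\C\setminus\Gamma$ which does not contain $\Sigma$. Extend the linearization of $f|\Gamma$ to a quasiconformal map $\psi:\overline V\to\overline\Delta$. Let $\widehat f$ be equal to $f$ outside $V$, and conjugate by $\psi$ to the rotation in $V$.

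The map $\widehat f$ is quasiregular. Pull back the standard complex structure by $\psi$ and then by the iterates of $\widehat f$, and keep the standard structure elsewhere. The result is invariant and has bounded dilatation. So $\widehat f$ is quasiconformally conjugate to a rational map.

Near the invariant compact set $\Sigma\subset J$ we have $\widehat f=f$. So the iterates of $\widehat f$ are not equicontinuous near any point of $\Sigma$. Hence the new rational map has degree at least two, and $V\cup D$ corresponds to a Siegel disk with rotation number $\pm\theta$. The boundary of this disk corresponds to $\Sigma$, and the critical points on the two sets correspond to each other. This completes the proof of the Main Theorem.

\section{Proof of Theorem B}

Suppose that $\delta_n\ge n^{-b}$ for infinitely many $n$. From now on $n$ is a large integer of this kind, and $m=\lfloor\sqrt n\rfloor$. Note that $q_{k+m}\ge c\,2^{m/2}q_k$, and that $2^{m/2}$ grows faster than any power of $n$.

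Let $\Gamma_k=\Psi_k(\{\Im\zeta=A_2\})$. Choose $\zeta_0$ of height $A_2$ with $|\Psi_n'(\zeta_0)|\ge c\delta_n$. For $0\le j\le q_n$ put
$$x_j=f^j(\Psi_n(\zeta_0)),\qquad s_j=|(f^j\circ\Psi_n)'(\zeta_0)| .$$
Then $s_0\ge cn^{-b}$, and the disks $B(x_j,cs_j)$, $j<q_n$, are pairwise disjoint. The points $x_j$ lie in $\Delta_{R_0}$, and by Lemma~\ref{julia} they accumulate only on $J$.

The cell centered at $x_0$ resembles a wandering domain. We will use the area argument to find a short time $l$ such that $x_{j+l}$ stays close to $x_j$ for a long time. We first show that this cannot happen.

\subsection{The orbit has no close companion}
Fix $b'>0$. The next two lemmas hold for $n$ large in terms of $b'$.

\begin{lemma}\label{chain}
Let $n/2\le k'<n$ and $0<l<q_{k'}$. Suppose that $x=x_j$ and $x'=x_{j\pm l}$ satisfy $|x'-x|\le2n^{b'}s_j$. Then $x$ lies in a connected union of at most $Cn^2$ cells, all of level at least $k'$. One of these cells has level $k'$ and its center lies on $\Gamma_{k'}$.
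\end{lemma}
\begin{proof}
Put $z_n=x$. For $k'\le i<n$, Lemma~\ref{nest} allows us to write $z_{i+1}=\Psi_i(\zeta_i')$, with $\ell_i=\Im\zeta_i'>A+20$. Let $\zeta_i$ be the point of height $A_2$ on the vertical line through $\zeta_i'$, and put $z_i=\Psi_i(\zeta_i)\in\Gamma_i$. Write $\sigma_i=|\Psi_i'(\zeta_i)|$ and $\sigma_n=s_j$. By Lemma~\ref{depth},
\begin{equation}\label{jump}
\sigma_{i+1}\le Ce^{-\ell_i}|\Psi_i'(\zeta_i')| .
\end{equation}
If $\ell_i\le\lambda_i$, then (\ref{jump}) and (K3) give $\sigma_{i+1}\le C\sigma_i$ and $|z_{i+1}-z_i|\le C\ell_i^C\sigma_i$.

We show by downward induction that $\ell_i\le C_3n$ for a suitable constant $C_3$. Assume this for all indices greater than $i$. Then $x$ and $x'$ lie within $C_4^n\sigma_{i+1}$ of $z_{i+1}$, where $C_4$ does not depend on $C_3$ once $n$ is large. Take $e^{C_3}=2C_4$. If $\ell_i>C_3n$, then by (\ref{jump}) both $x$ and $x'$ lie in the cell of level $i$ centered at $z_{i+1}$. This is impossible, since $0<l<q_i$.

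Now cover each segment $[\zeta_i',\zeta_i]$ by at most $Cn$ disks of radius $1/4$ centered on it, one of them at $\zeta_i$. Their images under $\Psi_i$ are the required cells.
\end{proof}

\begin{lemma}\label{companion}
There are no integers $n/2\le k\le n-3m$ and $1\le l\le2q_k$ such that
\begin{equation}\label{close}
|x_{j+l}-x_j|\le n^{b'}(s_j+s_{j+l})\quad\text{for all } 2q_k\le j\le q_{k+2m}-l .
\end{equation}
\end{lemma}
\begin{proof}
Suppose that there are. Put $k'=k+m$ and $N=q_{k'}$. Let $O$ consist of the first $N$ points of the orbit of a point of $\Gamma_{k'}$. For $o=\Psi_{k'}(\zeta)\in O$ put $\sigma(o)=|\Psi_{k'}'(\zeta)|$. Define the $1$-Lipschitz function
$$\Lambda(z)=\min_{o\in O}\big(|z-o|+\sigma(o)\big).$$

\emph{Step 1: $\rho_{O\cup S_0}\ge c/\Lambda$ on $\Delta_{R_0}$.} Let $t=\Lambda(z)$, and let $o$ realize the minimum. It suffices to find $o'\in O\cup\{0\}$ with $|o'-o|\asymp t$, and to compare with $\rho_{\{o,o',\infty\}}$. In the cyclic order given by $\Psi_{k'}$, the distance from $o''\in O$ to the next point is at most $C\sigma(o'')$. So $O$ follows, with small steps, a curve surrounding $h(\Delta_{1/2})$.

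If $O\subset\overline{B(o,t)}$, then $t\asymp1$ and we take $o'=0$. Otherwise let $o'$ be the first point after $o$ outside $\overline{B(o,t)}$, and let $o''$ be its predecessor. Either $o''=o$, or the cell centered at $o''$ omits $o$. In both cases $\sigma(o'')\le Ct$, and so $t<|o'-o|\le Ct$.

\emph{Step 2: a cluster far from $O$.} Let $S$ be the union of $S_N$, $O$ and $f^N(O)$. It has at most $CN$ points. There are at least $c\,2^{m/2}N$ disjoint disks $B(x_j,cs_j)$ with $q_{k+2m}/2\le j\le q_{k+2m}$. So one of them misses $S$ and has $\rho_S$-area at most $C2^{-m/2}$. Since $\rho_S^2$ is subharmonic, $\rho_S(x_j)s_j\le C2^{-m/4}$ for this $j$. By (\ref{schwarz}) and Step 1,
$$s_{j-t}\le C2^{-m/4}\Lambda(x_{j-t}),\qquad0\le t\le N .$$
Let $P=n^7$, so that $(P+1)l<N$. Put $y_i=x_{j-(P+1-i)l}$ for $0\le i\le P+1$. By (\ref{close}),
$$|y_{i+1}-y_i|\le Cn^{b'}2^{-m/4}\big(\Lambda(y_i)+\Lambda(y_{i+1})\big).$$
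Since $\Lambda$ is $1$-Lipschitz, all the points $y_i$ lie in $B(y_0,\Lambda_0/4)$, where $\Lambda_0=\Lambda(y_0)$.

\emph{Step 3: packing.} By (\ref{close}), Lemma~\ref{chain} applies to $y_0$ or to $y_1$. Map the resulting cells by $f^{il}$, $0\le i\le P$. For each $i$ we get a connected union of at most $Cn^2$ convex sets which meets $B(y_0,\Lambda_0/4)$.

One of these sets meets $B(y_0,\Lambda_0/2)$ and has diameter at least $c\Lambda_0/n^2$. This is clear if the union leaves $B(y_0,\Lambda_0/2)$. Otherwise consider the image $z$ of the center which lies on $\Gamma_{k'}$. In the coordinate of level $k'$ it is within distance $2$ of a point of $O$. So the image of that cell has diameter at least $c\Lambda(z)\ge c\Lambda_0/2$.

The chosen set meets $B(y_0,\Lambda_0)$ in area at least $c\Lambda_0^2/n^4$. At least $cP/n^2$ of the chosen sets are images of the same cell, and these are pairwise disjoint. Hence $P\le Cn^6$, a contradiction.
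\end{proof}

\subsection{Small images have bounded valence}
For a bounded set $V\subset\C$, let $\Fill V$ be the union of $V$ and the bounded components of its complement. If $V$ is a domain or a continuum and $f$ has no pole near $\Fill V$, then $f(\Fill V)\subset\Fill f(V)$. This applies to every sufficiently small such set containing a point $x_j$, $j<q_n$, because $x_{j+1}\in\Delta_{R_0}$.

We also need the estimate
\begin{equation}\label{crit}
\dist(a,W_n(A))\ge e^{-Cn}\quad\text{for every critical point }a\in\C .
\end{equation}
Indeed $a\notin W_{k+1}$, and each point of $W_{k+1}(A)$ is at bounded hyperbolic distance in $W_{k+1}$ from $W_{k+1}(A_1)\subset W_k(A)$. By Koebe's theorem, $\dist(a,W_{k+1}(A))\ge c\dist(a,W_k(A))$.

\begin{lemma}\label{valence}
Let $V$ be a Jordan domain and let $E'\subset V$ be a closed Jordan disk containing $0$. Let $v_n$ be affine coordinates with $v_n(x_0)=0$, and let $k=k(n)\le n-3m$. Suppose that
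$$\max_{j\le q_{k+3m}}\diam f^j\circ v_n^{-1}(V)\to0 .$$
Then there is $d'$, independent of $n$, such that $f^j\circ v_n^{-1}$ is at most $d'$-to-one on $E'$ for all $j\le q_{k+2m}$.
\end{lemma}
\begin{proof}
Let $V_j$ and $E_j$ be the filled images of $V$ and $E'$ under $f^j\circ v_n^{-1}$. The domains $V_j$ are simply connected, $f(V_j)\subset V_{j+1}$, and $f(E_j)\subset E_{j+1}$. Let $\eta_j$ be the radius of the smallest closed hyperbolic disk in $V_j$, centered at $x_j$, which contains the image of $E'$. This disk contains $E_j$. By the Schwarz lemma $\eta_{j+1}\le\eta_j$, and $\eta_0$ does not depend on $n$.

Call $j<q_{k+2m}$ \emph{singular} if $f$ is not injective on $E_j$. It suffices to bound the number of singular times. For large $n$, at a singular time $V_j$ lies near a critical point $a\in J$, where $f$ is a power map in a local coordinate. Then
\begin{equation}\label{near}
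\dist(a,E_j)\le C\diam E_j .
\end{equation}
Moreover $f(a)\in E_{j+1}$. Otherwise the relevant root of $z-f(a)$ would have a branch on $E_{j+1}$, and $f$ would be injective on the connected set $E_j$.

The component of $f^{-1}(V_{j+1})$ containing $a$ contains $V_j$. In Riemann coordinates centered at $a$ and $f(a)$, the map $f$ from this component to $V_{j+1}$ is $u\mapsto u^e$, with $2\le e\le d$. The set $E_j$ lies in a disk $|u|\le r$, where $r<1$ depends only on $\eta_0$ and $d$. On this disk $u^e$ contracts the hyperbolic metric by a definite factor. So $\eta_j$ decreases by a definite factor at each singular time.

Fix a large constant $R_1$, to be specified below. At a singular time put $t=\max_{z\in E_j}|z-a|$. By (\ref{near}) and Koebe's theorem, after a bounded number of singular times we always have $V_j\supset B(a,R_1t)$. We claim that from then on each critical point occurs at most once.

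Suppose that $a$ occurs at two such times $j<j'$. Put $g=f^{j'-j}$ and $\mathcal M(r)=\max_{|z-a|\le r}|g(z)-g(a)|$. We have $E_{j'}\subset\overline{B(g(a),\mathcal M(t))}$. So (\ref{near}) at time $j'$ gives $|g(a)-a|\le C_5\mathcal M(t)$. Since $a\in J$, the map $g$ cannot send $\overline{B(a,t)}$ into $B(a,t)$. Hence $\mathcal M(t)\ge t/(C_5+1)$.

Let $r\ge R_1t$, and suppose that $g$ is bounded and holomorphic on $B(a,r)$. By subordination and Koebe's theorems,
$$\Fill g(B(a,r))\supset B(g(a),\mathcal M(r/2)/8).$$
Since $g'(a)=0$, we have $\mathcal M(r/2)\ge(r/2t)^2\mathcal M(t)$. If $R_1$ is large in terms of $C_5$, it follows that $\Fill g(B(a,r))\supset B(a,2r)$. By induction,
$$V_{j+i(j'-j)}\supset B(a,2^iR_1t)$$
as long as the index is at most $q_{k+3m}$. This allows $i=n^2$. But $t\ge e^{-Cn}$ by (\ref{crit}), and the domains $V_j$ are small. This contradiction proves the claim and the lemma.
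\end{proof}

\subsection{Proof of Theorem B}
Let $R(N)$ be the supremum of the radii $r$ such that $\diam f^j(B(x_0,r))\le1$ for $0\le j\le N$. This function is non-increasing, and $cn^{-b}\le R(N)\le1$ for $N\le q_n$.

\emph{Step 1: choice of a level.} Consider the levels $k_i=\lceil n/2\rceil+3mi$, for $0\le i\le\sqrt n/7$. The number $R(q_{k_i})$ can be halved only $O(\log n)$ times. So there is a run of $\lfloor n^{1/4}\rfloor$ consecutive indices along which it changes by a factor less than $2$. Let $R_*$ be its last value in the run, and put $v_n(z)=(z-x_0)/R_*$.

The sets $v_n(f^{-N}(S_0))$ increase with $N$. Since the sphere is compact and the length of the run tends to infinity, we can choose $k=k_i$ in the run, not among its last two terms, so that the spherical Hausdorff distance between
$$v_n(f^{-q_k}(S_0))\quad\text{and}\quad v_n(f^{-q_{k+3m}}(S_0))$$
tends to $0$. Along a subsequence these two sets have a common limit $Z$.

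\emph{Step 2: a limiting Fatou component.} Let $\Omega$ be the set of points of $\C$ which have a neighborhood $V$ with
$$\max_{j\le q_{k+3m}}\diam f^j\circ v_n^{-1}(V)\to0 .$$
We claim that $\Delta\subset\Omega$. The maps $f^j\circ v_n^{-1}$, $j\le q_{k+6m}$, are uniformly bounded on $\Delta$. Suppose that a sequence of them, with $j\le q_{k+3m}$, has a non-constant limit. Then their images contain a fixed disk about $\lim x_j$. Since $q_{k+6m}-q_{k+3m}\to\infty$, all iterates of $f$ are uniformly bounded on that disk. But $\lim x_j\in J$. This proves the claim. On the other hand $\Omega\ne\C$, because $R(q_k)\le2R_*$.

Let $U$ be the component of $\Omega$ containing $0$. The iterates of a Jordan curve in $U$ are small, so they surround no pole of $f$. By the maximum principle, $U$ is simply connected. Moreover $\partial U\subset Z$. Indeed, near a point of $\partial U\setminus Z$ the maps $f^j\circ v_n^{-1}$, $j\le q_{k+3m}$, would omit $S_0$ and form a normal family. All their limits would be finite constants, and the point would belong to $\Omega$.

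\emph{Step 3: a close companion.} Choose a closed Jordan disk $E\subset U$, with $0$ in its interior, whose hyperbolic area exceeds $C_0d^{2d-2}$. Let $E_j=\Fill f^j\circ v_n^{-1}(E)$.

Suppose that for infinitely many $n$ the sets $E_j$, $0\le j\le2q_k$, are pairwise disjoint. Then at most $2d-2$ of them contain a critical value. As in the proof of Lemma~\ref{valence}, $f$ is injective on $E_j$ whenever $E_{j+1}$ contains no critical value. So the maps $f^j\circ v_n^{-1}$, $j\le2q_k$, are at most $d^{2d-2}$-to-one on $E$. This contradicts Lemma~\ref{area}, applied with $Z_n=f^{-q_k}(S_0)$ and the times $q_k<j\le2q_k$.

So for large $n$ two of these sets meet, and their forward images continue to meet. Thus there is $1\le l\le2q_k$ such that
\begin{equation}\label{meet}
E_j\cap E_{j+l}\ne\emptyset\quad\text{for }2q_k\le j\le q_{k+2m}-l .
\end{equation}

Choose a closed Jordan disk $E'\subset U$ whose interior contains $E$. By Lemma~\ref{valence}, the maps $\psi=f^j\circ v_n^{-1}$, $j\le q_{k+2m}$, are at most $d'$-to-one on $E'$. By Cartwright's theorem \cite[Chapter 2]{Ha}, a $d'$-valent function $\sum a_iu^i$ on $\Delta$ is bounded on $\Delta_t$, for $t<1$, by $C(d',t)\max_{i\le d'}|a_i|$. Together with Cauchy's inequalities this gives
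$$\diam\psi(E)\le Cr^{-d'}\diam\psi(\Delta_r)$$
for all small $r$. Take $r=cn^{-b}$. Then $v_n^{-1}(\Delta_r)$ lies in the cell of level $n$ centered at $x_0$, so $\diam\psi(\Delta_r)\le Cs_j$. Hence
$$\diam E_j\le Cn^{bd'}s_j,\qquad j\le q_{k+2m}.$$
Since $x_j\in E_j$, this and (\ref{meet}) give (\ref{close}) with $b'=bd'+1$. That contradicts Lemma~\ref{companion}, and Theorem B is proved. \qed

\end{document}
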